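\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumerate}
\usepackage{hyperref}

\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HFin}{\mathbf{HFin}}
\newcommand{\Der}{\mathbf{Der}}
\newcommand{\Rex}{\mathbf{Rex}}
\newcommand{\Sk}{\mathbf{Sk}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Cat}{\mathbf{Cat}_\infty}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\HO}{\mathrm{HO}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
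\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[The $K$-theory of triangulated derivators]{A higher Adams representability theorem and the $K$-theory of triangulated derivators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an algebraic $K$-theory functor from the homotopy category of triangulated derivators, defined on finite diagram shapes, to the stable homotopy category. It agrees with the $K$-theories of Quillen and Waldhausen, and it satisfies localization and additivity. These are the three properties that Maltsiniotis conjectured for his own derivator $K$-theory, which is known not to have all of them. The derivators may have any size and need not have models, and their morphisms need only be pseudonatural. In particular, Waldhausen categories with equivalent derivators have equivalent $K$-theory spectra. The proof rests on a version of Adams's representability theorem for groupoid-valued functors, which, unlike the classical one, sees phantom maps.
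\end{abstract}

\maketitle

\section{Introduction}

The algebraic $K$-theory of a homotopy theory cannot be read off from its triangulated homotopy category \cite{schlichting}. The next candidate is its derivator, which records the homotopy categories of diagrams of all finite shapes. One restricts to finite shapes because infinite sums make $K$-theory vanish. Maltsiniotis \cite{malt} and Garkusha \cite{garkusha} defined a $K$-theory of derivators, and Maltsiniotis conjectured three properties for it: agreement with Quillen's $K$-theory of exact categories, localization, and additivity. Behind these conjectures stands an existence problem. Is there \emph{any} $K$-theory of triangulated derivators, invariant under equivalence, that has these three properties? We show that there is.

Much of the earlier work points the other way. For Maltsiniotis's construction, additivity holds \cite{cn}, and so does agreement in degrees $0$ and $1$ \cite{muro,raptis}. But Muro and Raptis showed that it cannot satisfy both agreement and localization \cite{mr1}. They later defined a second $K$-theory of derivators, which agrees with Waldhausen's but is not invariant under equivalences, and proved that its best invariant approximation is Maltsiniotis's \cite{mr2}. To\"en and Vezzosi showed that Waldhausen $K$-theory does not factor coherently through the 2-category of derivators \cite{tv}. On the positive side, the presentations of $K$-groups by binary complexes \cite{grayson,kw} suggest that the individual groups should be visible in finite diagrams. They do not address spectra, or derivators without a model.

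Our method comes from Arlin's comparison of quasicategories with prederivators \cite{arlin}, which follows earlier work of Renaudin \cite{renaudin}. Arlin uses two ideas. The first is to present a quasicategory as a localization of an ordinary category, so that a pseudonatural transformation can be evaluated on a universal diagram. The second is to test with groupoids of maps out of finite objects where sets of homotopy classes are too coarse; see also \cite{ac}. For finite shapes, he observes that a telescope argument handles countable quasicategories, and he conjectures that pseudonatural transformations need not come from functors in general. We therefore make no attempt to lift them. We apply the first idea to one finite piece at a time, and we apply the second to \emph{spectra}, where it turns out that groupoids retain the whole homotopy category.

\subsection*{Summary of Results}

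Write $\HO(\C)$ for the derivator of an $\infty$-category $\C$.

\emph{First result:} Theorem \ref{adams} shows that the functor sending a spectrum $Y$ to the fundamental groupoids of the spaces $\Map(T,Y)$, for $T$ a finite spectrum, is fully faithful on homotopy categories. It also identifies the image. Adams's theorem \cite{adams} is the analogue for sets, where faithfulness fails.

\emph{Second result:} Theorem \ref{agreement} and its corollaries show that the spectrum $K(\C)$ of a pointed $\infty$-category with finite colimits depends only on $\HO(\C)$. The dependence is functorial, in the stable homotopy category, for all exact pseudonatural transformations.

\emph{Third result:} Theorem \ref{main} extends this functor to all triangulated derivators, and proves localization and additivity for it. This solves the problem above.

The same results hold for every spectrum-valued localizing invariant that preserves filtered colimits, such as nonconnective $K$-theory and topological Hochschild homology.

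\emph{Conventions:} We use quasicategories as in \cite{htt}, and regard 2-categories with invertible 2-morphisms as $\infty$-categories. We write $\Sp^\omega\subset\Sp$ for finite spectra, $[T,Y]$ for homotopy classes, and $\tau$ for the 1-truncation of a space, which we identify with its fundamental groupoid. We write $\Rex$ for the $\infty$-category of small pointed $\infty$-categories with finite colimits and the functors preserving them. A functor is \emph{finitary} if it preserves filtered colimits.

\section{Background on derivators}

Let $\HFin$ be the category of homotopy finite (or finite direct) categories, those whose nerves have finitely many nondegenerate simplices. We take their objects and arrows to be hereditarily finite sets, so that $\HFin$ is countable. These categories have no isomorphisms other than identities, so $\HFin$ is a full subcategory of $\Cat$. Put $\square=[1]\times[1]$, and let $\ulcorner\subset\square$ omit the terminal object.

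A \emph{prederivator} $\D$ is a contravariant 2-functor from homotopy finite categories to small categories. We write $u^*=\D(u)$, and $X_j$ for the value of $X\in\D(J)$ at $j\in J$. The axioms are those of \cite[Section 2.2]{mr2}.

\begin{definition}
A prederivator is a \emph{right derivator} if it takes finite coproducts to products, isomorphisms are detected on values, and each $u^*$ has a left adjoint $u_!$ given by the pointwise formula. It is \emph{pointed} if its values have zero objects, preserved by each $u^*$. A pointed right derivator is \emph{triangulated} if
\begin{enumerate}[(1)]
\item each $u^*$ also has a right adjoint given by the pointwise formula,
\item each $\D(J\times[1])\to\D(J)^{[1]}$ is full and essentially surjective, and
\item cartesian and cocartesian squares coincide.
\end{enumerate}
A pseudonatural transformation is \emph{exact} if it preserves zero objects and cocartesian squares. Pointed right derivators, exact morphisms and invertible modifications form the 2-category $\Der$.
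\end{definition}

Cocontinuous morphisms are exact, and so are equivalences of prederivators. The formula $\HO(\C)(J)=\Ho(\C^J)$ defines a functor $\HO:\Rex\to\Der$, which takes stable $\infty$-categories to triangulated derivators.

We shall use the following standard facts about a triangulated derivator $\D$ \cite{malt,groth,gps}. We write $\colim_J$ for left Kan extension along $J\to[0]$.

\begin{enumerate}[(F1)]
\item If $u$ is fully faithful, the unit $1\to u^*u_!$ is invertible.
\item Let $\pi:\int A\to I$ be the Grothendieck construction of $A:I\to\HFin$. Then $\pi_!$ commutes with base change along any $I'\to I$. In particular, $(\pi_!X)_i\cong\colim_{A(i)}X$.
\item Call $u:J\to J'$ \emph{cofinal} if each comma category $x\downarrow u$ is connected to $[0]$ by a chain of adjunctions. Then $\colim_Ju^*\to\colim_{J'}$ is invertible.
\item Each $\D(J)$ is triangulated. Restrictions, Kan extensions and exact morphisms induce triangulated functors. A cocartesian square has a Mayer--Vietoris triangle, and so is a weak pushout in $\D([0])$.
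\end{enumerate}

\begin{lemma}\label{levelwise}
Let $q:\D\to\E$ be an exact morphism of triangulated derivators. If the functor $\D(J)/\ker q_J\to\E(J)$ out of the Verdier quotient is an equivalence for $J=[0]$, then it is one for every $J$. In particular, $q$ is an equivalence if $q_{[0]}$ is.
\end{lemma}

\begin{proof}
A diagram lies in $\ker q_J$ exactly when its values lie in $\ker q_{[0]}$. For $j\in J$ we have $(j_!Y)_k\cong\bigoplus_{J(j,k)}Y$. So $j_!$ commutes with $q$, and the adjunction $j_!\dashv j^*$ descends to the Verdier quotients. Our functor is therefore bijective on maps out of the objects $j_!Y$.

List the objects $j_1,\dots,j_n$ of $J$ so that all arrows point forward. If $X$ vanishes at $j_1,\dots,j_{r-1}$, then the cone of $(j_r)_!X_{j_r}\to X$ vanishes at $j_1,\dots,j_r$. Hence the objects $j_!Y$ generate $\D(J)$ as a triangulated category, and likewise for $\E(J)$. Full faithfulness follows from the five lemma. The essential image is then a triangulated subcategory containing the generators.
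\end{proof}

Recall that a \emph{category of cofibrant objects} \cite{kbrown} has an initial object, a subcategory of weak equivalences satisfying two-out-of-three, and a subcategory of cofibrations. Both subcategories contain the isomorphisms. Every object is cofibrant. Pushouts of cofibrations exist and are cofibrations, and those of trivial cofibrations are trivial. Every map is a cofibration followed by a weak equivalence.

\begin{thm}[{\cite{kbrown}, \cite[Sections 7.5 and 7.6]{cisinski}; see also \cite{lenz}}]\label{cofcat}
Let $\W$ be a category of cofibrant objects, and $\C$ its $\infty$-categorical localization.
\begin{enumerate}[(1)]
\item The $\infty$-category $\C$ has finite colimits, and $\W\to\C$ preserves the initial object and pushouts along cofibrations.
\item Every morphism of $\Ho(\C)$ has the form $s^{-1}f$, with $f$ a map and $s$ a weak equivalence of $\W$.
\item For $I\in\HFin$, the category $\Ho(\C^I)$ is the localization of $\W^I$ at the pointwise weak equivalences.
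\end{enumerate}
Moreover, a functor preserving finite colimits between finitely cocomplete $\infty$-categories is an equivalence if it is one on homotopy categories.
\end{thm}

\section{The basic construction}

We attach to each derivator a groupoid-valued functor on finite spectra. Fix a finitary functor $E:\Rex\to\Sp$. The main example is connective $K$-theory \cite{barwick}. A finitary functor on stable $\infty$-categories gives another, by precomposition with Spanier--Whitehead stabilization.

\begin{definition}
A \emph{sketch} $\sigma$ is a category $J_\sigma\in\HFin$ with three sets of \emph{relations}: a set of arrows containing the identities, a set of objects, and a set of functors $\square\to J_\sigma$. Sketches and the functors preserving these sets form a category $\Sk$.

A \emph{model} of $\sigma$, in $\C\in\Rex$ or in $\D\in\Der$, is a $J_\sigma$-diagram in which the chosen arrows are invertible, the chosen objects are zero, and the chosen squares are cocartesian. We write $\Mod(\sigma,\C)\subset\Map(J_\sigma,\C)$ for the space of models in $\C$, and $\Phi_\D(\sigma)$ for the groupoid of models in $\D$.
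\end{definition}

The functor $\Mod(\sigma,-)$ on the presentable $\infty$-category $\Rex$ preserves limits and filtered colimits, so it is corepresented by some $\F(\sigma)$. This gives a functor $\F:\Sk\to\Rex$. Exact morphisms preserve models, so $\Phi$ is a functor from $\Der$ to the $\infty$-category $\mathcal P(\Sk)$ of presheaves of spaces. By the definition of $\HO$, there is a natural equivalence
\begin{equation}\label{truncation}
\Phi_{\HO(\C)}\simeq\tau\,\Mod(-,\C).
\end{equation}

Let $\G$ be the $\infty$-category of functors from $(\Sp^\omega)^{\op}$ to 1-truncated spaces. It is cocomplete, and its mapping spaces are 1-truncated. Define a finitary functor
\[h:\Sp\to\G,\qquad h_Y(T)=\tau\,\Map(T,Y).\]

\begin{definition}
Let $L:\mathcal P(\Sk)\to\G$ be the colimit-preserving extension of $\sigma\mapsto h_{E\F(\sigma)}$. The functor $H:\Der\to\G$ is given by $H_\D=L(\Phi_\D)$.
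\end{definition}

Explicitly, $H_\D(T)$ is the colimit of the groupoids $\tau\,\Map(T,E\F(\sigma))$ over all sketches $\sigma$ equipped with a model in $\D$. It is essential to truncate before taking the colimit, and the next section shows how to recover a spectrum afterwards.

\section{Adams's theorem for groupoid-valued functors}

A \emph{null sequence} is a composable pair of maps with a chosen nullhomotopy of the composite. A null sequence $A\to B\to C$ of pointed groupoids is \emph{exact} if $A\to\fib(B\to C)$ is bijective on $\pi_0$. Call $H\in\G$ \emph{homological} if it takes finite sums to products and cofiber sequences to exact sequences. The values of such a functor are pointed, since $H(0)$ is contractible. A null sequence of homological functors is \emph{exact} if it is so at every $T$. Filtered colimits preserve exact sequences and homological functors, because they commute with finite limits and with $\pi_0$.

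\begin{thm}\label{adams}
\begin{enumerate}[(1)]
\item For spectra $Y$ and $Z$, the map $\Map(Y,Z)\to\Map(h_Y,h_Z)$ has connected homotopy fibers.
\item The essential image of $h$ consists of the homological functors.
\item A null sequence of spectra is a fiber sequence if and only if its image under $h$ is exact.
\end{enumerate}
\end{thm}

Here connected spaces are nonempty. We record the consequence that we shall use.

\begin{cor}\label{lifting}
The functor $h$ is an equivalence from $\Ho(\Sp)$ to the homotopy category of homological functors. Every exact sequence of homological functors is equivalent to the image of a fiber sequence of spectra.
\end{cor}

\begin{proof}
The first claim follows from (1) and (2). For the second, lift the three objects by (2) and the two maps by (1). Paths lift along a map with connected fibers, so (1) lifts the nullhomotopy as well. Now apply (3).
\end{proof}

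The proof of the theorem uses two classical results. Call a spectrum \emph{pure projective} if it is a retract of a sum of finite spectra.

\begin{thm}[\cite{adams,neeman,cs}]\label{classical}
Every cohomological functor $\Ho(\Sp^\omega)^{\op}\to\mathbf{Ab}$ is isomorphic to $[-,Y]$ for some spectrum $Y$. Every spectrum $Y$ lies in a cofiber sequence $Q\to P\to Y$ in which $P$ and $Q$ are pure projective and $[T,P]\to[T,Y]$ is onto for all finite $T$.
\end{thm}

The principle that short resolutions make a truncation harmless goes back to Bousfield and Franke. We use it in the form of product-preserving presheaves, as in \cite{pp}.

\begin{proof}[Proof of Theorem \ref{adams}]
We begin with an observation. For a map $A\to B$ of spaces with $B$ pointed, the map
\begin{equation}\label{fibers}
\fib(A\to B)\longrightarrow\fib(\tau A\to\tau B)
\end{equation}
has connected fibers, since each is the fiber of a map between simply connected spaces. In particular it is bijective on $\pi_0$. This proves (3), and shows that each $h_Y$ is homological.

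Since $\Sp^\omega$ is additive, a product-preserving presheaf of spaces on it lifts uniquely to a presheaf of connective spectra \cite[Section C.1.5]{sag}. Colimits of the latter are computed pointwise. Let $\nu Y$ be the presheaf $\Map(-,Y)$, so that $h_Y=\tau\nu Y$. For a homological $H$ we then have $\Map(h_Y,H)\simeq\Map(\nu Y,H)$.

The functor $\nu$ preserves sums. By the Yoneda lemma, if $P=\bigoplus T_i$ with each $T_i$ finite, then $\Map(\nu P,H)\simeq\prod H(T_i)$. Passing to retracts, we find for every pure projective $P$ that
\begin{equation}\label{projective}
\Map(\nu P,h_Z)\simeq\tau\,\Map(P,Z),\qquad
\pi_0\Map(\nu P,H)\cong\mathrm{Nat}([-,P],\pi_0H).
\end{equation}

Given $Y$, choose $Q\to P\to Y$ as in Theorem \ref{classical}. Then $\nu Q\to\nu P\to\nu Y$ is pointwise a fiber sequence of connective spectra whose second map is onto on $\pi_0$. It is thus a cofiber sequence, and
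\begin{equation}\label{resolution}
\Map(\nu Y,H)\simeq\fib\bigl(\Map(\nu P,H)\to\Map(\nu Q,H)\bigr).
\end{equation}
Take $H=h_Z$. By \eqref{projective} and \eqref{resolution}, the map in (1) is the map \eqref{fibers} for $\Map(P,Z)\to\Map(Q,Z)$. This proves (1).

Finally, let $H$ be homological. Then $\pi_0H$ is cohomological, so there is an isomorphism $\theta:[-,Y]\to\pi_0H$ for some $Y$. Resolve $Y$ as above. By \eqref{projective}, the composite $[-,P]\to[-,Y]\to\pi_0H$ comes from a map $\nu P\to H$ whose restriction to $\nu Q$ is null. By \eqref{resolution} this extends to $\nu Y$, and so gives a map $h_Y\to H$. It induces $\theta$ on $\pi_0$, because $[-,P]\to[-,Y]$ is onto. The cofiber sequence $T\to0\to\Sigma T$ gives an isomorphism $\pi_0H(\Sigma T)\cong\pi_1H(T)$ that is natural in the homological functor $H$. So $h_Y\to H$ is also bijective on $\pi_1$, and is an equivalence.
\end{proof}

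\section{The factorization of $K$-theory through $\HO$}

In this section we compute $H$ on derivators that have a model.

\begin{thm}\label{agreement}
There is an equivalence $H_{\HO(\C)}\simeq h_{E(\C)}$, natural in $\C\in\Rex$.
\end{thm}

Let us draw the consequences before giving the proof.

\begin{cor}\label{functor}
Let $\Der_E\subset\Der$ be the full sub-2-category of those $\D$ for which $H_\D$ is homological. It contains the image of $\HO$. There is a functor $\widehat E:\Ho(\Der_E)\to\Ho(\Sp)$ with natural isomorphisms $h_{\widehat E(\D)}\cong H_\D$ and $\widehat E(\HO(\C))\cong E(\C)$.
\end{cor}

\begin{proof}
Compose $H$ with an inverse of the equivalence in Corollary \ref{lifting}.
\end{proof}

\begin{cor}\label{invariance}
If $\C,\C'\in\Rex$ have equivalent prederivators on $\HFin$, then $K(\C)\simeq K(\C')$ as spectra. The same holds for derivable, strongly saturated Waldhausen categories in the sense of \cite{mr2}.
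\end{cor}

\begin{proof}
Functors preserve isomorphisms, which gives the first claim. A Waldhausen category as in the statement has the same derivator as its $\infty$-categorical localization, by Theorem \ref{cofcat}. It also has the same $K$-theory \cite{bgt,barwick}.
\end{proof}

Now fix $\C$. Let $\I$ be the $\infty$-category of pairs $(\sigma,X)$, where $X$ is a model of $\sigma$ in $\C$. Thus $\I\to\Sk$ is the right fibration classified by $\Mod(-,\C)$. Let $w$ be the class of morphisms of $\I$ that $\F$ inverts. The proof has three steps.
\begin{enumerate}[(1)]
\item The categories $\F(\sigma)$, indexed by $\I$, have colimit $\C$. This is Lemma \ref{dense}.
\item Although $\I$ need not be filtered, its localization $\I[w^{-1}]$ is. This is Lemma \ref{filtered}.
\item The derivator knows enough about $\I$ to compute colimits in $\G$.
\end{enumerate}

\begin{lemma}\label{dense}
The canonical map $\colim_\I\F(\sigma)\to\C$ is an equivalence in $\Rex$.
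\end{lemma}

\begin{proof}
The forgetful functor $\I\to\HFin_{/\C}$ has a left adjoint, which imposes only the identity arrows as relations. It is therefore cofinal. The subcategory $\HFin\subset\Cat$ is dense, since it contains $\Delta$. So $\colim_\I J_\sigma\simeq\C$ in $\Cat$. For $\C'\in\Rex$, it follows that $\lim_\I\Mod(\sigma,\C')$ is a union of components of
\[\lim\nolimits_\I\Map(J_\sigma,\C')\simeq\Map(\C,\C').\]
These components consist of the functors that take every model of every sketch to a model. They are exactly the functors that preserve zero objects and pushouts.
\end{proof}

\begin{lemma}\label{filtered}
The $\infty$-category $\I[w^{-1}]$ is filtered.
\end{lemma}

\begin{proof}
It is the filtered colimit of the localizations $A[w^{-1}]$, where $A$ runs over the finite simplicial subsets of $\I$. Any finite diagram in $\I[w^{-1}]$ factors through one of these. Localizations are cofinal \cite[Section 7.1]{cisinski}, and each $A$ receives a cofinal map from a finite poset \cite[Section 4.2.3]{htt}. So it is enough to show that a diagram $B\to\I$, indexed by a finite poset, has a cocone in $\I[w^{-1}]$.

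Such a diagram consists of a functor $b\mapsto\sigma_b$ to $\Sk$ and a point of $\lim_b\Mod(\sigma_b,\C)$. Write $J_b=J_{\sigma_b}$. Let $q:J\to B$ be the Grothendieck construction of $b\mapsto J_b$. Make $J$ into a sketch $\sigma$ by imposing the relations of each fiber $\sigma_b$ and choosing all cocartesian arrows to be inverted. Let $\sigma^b$ be the restriction of $\sigma$ to $J^b=q^{-1}(B_{\le b})$. Pushing forward to the fiber over $b$ gives morphisms of sketches, natural in $b$:
\begin{equation}\label{zigzag}
\sigma_b\xleftarrow{\ \pi_b\ }\sigma^b\longrightarrow\sigma.
\end{equation}

The functor $\pi_b$ is left adjoint to the fully faithful inclusion $J_b\subset J^b$, and the unit consists of cocartesian arrows. So $\pi_b$ is the localization of $J^b$ at its cocartesian arrows. It takes relations to relations, and every relation of $\sigma_b$ is one of $\sigma^b$. Hence $\F(\pi_b)$ is an equivalence.

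An $n$-simplex of the nerve of $J$ lies in $J^b$ exactly when its last vertex does. So the functor $b\mapsto N_n(J^b)$ is a coproduct of corepresentables, with homotopy colimit $N_n(J)$. It follows that $J\simeq\colim_bJ^b$ in $\Cat$. Every relation of $\sigma$ lies in some $\sigma^b$, and therefore
\[\Mod(\sigma,\C)\simeq\lim\nolimits_b\Mod(\sigma^b,\C)\simeq\lim\nolimits_b\Mod(\sigma_b,\C).\]
The given point of the right side thus lifts \eqref{zigzag} to a zigzag of natural transformations in $\I$. Its left leg lies in $w$, so it gives the desired cocone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{agreement}]
Since mapping spaces in $\G$ are 1-truncated, the right adjoint of $L$ takes values in 1-truncated presheaves. So $L$ inverts the map from any presheaf to its 1-truncation. By \eqref{truncation},
\[H_{\HO(\C)}\simeq L\bigl(\Mod(-,\C)\bigr)\simeq\colim_\I h_{E\F(\sigma)}.\]
The right side is the value at $\C$ of the left Kan extension of $hE\F$ along $\F$, so it maps naturally to $h_{E(\C)}$. We may replace $\I$ by $\I[w^{-1}]$ in this colimit and in that of Lemma \ref{dense}, because localizations are cofinal. By Lemma \ref{filtered} both colimits are then filtered. Since $hE$ is finitary, the map is an equivalence.
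\end{proof}

\section{Triangulated derivators without a model}

A sequence $\A\xrightarrow{i}\D\xrightarrow{q}\E$ of exact morphisms of triangulated derivators is a \emph{Verdier sequence} if $i_{[0]}$ is an equivalence onto $\ker q_{[0]}$ and $\D([0])/\ker q_{[0]}\to\E([0])$ is an equivalence. Let $\mathrm{Ex}(\D)$ be the triangulated derivator of cofiber sequences in $\D$, that is, of cocartesian squares with lower left corner zero. Call $E$ \emph{localizing} if it takes $\C'\to\C\to\C/\C'$ to a fiber sequence whenever $\C'$ is a thick subcategory of a stable $\C$. Connective $K$-theory is localizing in this sense \cite{barwick,hls}.

\begin{thm}\label{main}
Every triangulated derivator lies in $\Der_E$. If $E$ is localizing, then the functor $\widehat E$ of Corollary \ref{functor} has the following properties.
\begin{enumerate}[(1)]
\item \emph{Agreement.} For stable $\C$, there is a natural isomorphism $\widehat E(\HO(\C))\cong E(\C)$.
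\item \emph{Localization.} For a Verdier sequence $\A\to\D\to\E$, the maps $\widehat E(\A)\to\widehat E(\D)\to\widehat E(\E)$ extend to a distinguished triangle.
\item \emph{Additivity.} The first and last terms of a cofiber sequence induce an isomorphism $\widehat E(\mathrm{Ex}(\D))\cong\widehat E(\D)\oplus\widehat E(\D)$.
\end{enumerate}
\end{thm}

\begin{cor}
The functor $\widehat K$ on triangulated derivators satisfies localization and additivity. Its value on the bounded derivator $J\mapsto D^b(\mathcal E^J)$ of an exact category $\mathcal E$ is naturally isomorphic to the Quillen $K$-theory spectrum of $\mathcal E$.
\end{cor}

\begin{proof}
That derivator is $\HO$ of the bounded derived $\infty$-category of $\mathcal E$, by Theorem \ref{cofcat}. The $K$-theory of the latter is that of $\mathcal E$, by the Gillet--Waldhausen theorem \cite[1.11.7]{tt}.
\end{proof}

Each assertion of Theorem \ref{main} will follow from a statement about $H$ that is stable under filtered colimits. So the main task is to treat countable derivators.

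\subsection*{Countable derivators}

\begin{prop}\label{countable}
If $\D$ is a triangulated derivator and $\D([0])$ is countable, then $\D\simeq\HO(\C)$ for a stable $\infty$-category $\C$.
\end{prop}

The argument is a form of E.~H.~Brown's construction of a representing object. Kaledin \cite{kaledin} proves a representability theorem of this kind for fibrations indexed by infinite posets. We proceed as follows.
\begin{enumerate}[(1)]
\item We build a category $P$ carrying a universal diagram, which plays the role of the category of simplices in \cite{arlin}. This is Lemma \ref{universal}.
\item We show that finite categories over $P$ form a category of cofibrant objects, mapping to $\D$. This is Lemmas \ref{morphism} and \ref{pushouts}.
\item We show that its localization is the required $\C$.
\end{enumerate}

Suppose given full inclusions $P_0\subset P_1\subset\cdots$ in $\HFin$, with union $P$, together with objects $X_n\in\D(P_n)$ and isomorphisms $X_{n+1}|_{P_n}\cong X_n$. A functor $p:I\to P$ with $I\in\HFin$ lands in some $P_n$, so it determines an object $p^*X\in\D(I)$ up to canonical isomorphism. Let $\W$ be the category of such pairs $(I,p)$ and functors over $P$. Define
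\[F:\W\to\D([0]),\qquad F(I,p)=\colim_Ip^*X.\]
Call a map of $\W$ a \emph{weak equivalence} if $F$ inverts it, and let $\Ho(\W)$ be the resulting localization.

\begin{lemma}\label{universal}
If $\D([0])$ is countable, then $P$ and $X$ can be chosen with the following property.
\begin{itemize}
\item[$(*)$] For each $A\in\W$ and each $\varphi:FA\to Y$ in $\D([0])$, there are $f:A\to A'$ in $\Ho(\W)$ and an isomorphism $\theta:FA'\to Y$ with $\theta\circ Ff=\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $P_0=\emptyset$. Each stage presents countably many pairs $(A,\varphi)$, so it suffices to treat one pair in passing from $P_n$ to $P_{n+1}$. Let $A=(I,p)$ with $p:I\to P_n$.

Let $P_{n+1}$ be the Grothendieck construction of the span $P_n\xleftarrow{p}I\to[0]$, and let $\infty$ be the object coming from $[0]$. Let $v:P^-\to P_{n+1}$ be the inclusion of the complement of $\infty$, and $r:P^-\to P_n$ the retraction that is $p$ on $I$. Put $X^+=v_!r^*X_n$. Then $v^*X^+\cong r^*X_n$ by (F1), and $X^+_\infty\cong FA$ because $v\downarrow\infty=I$.

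Choose a distinguished triangle $N\to FA\xrightarrow{\varphi}Y\to\Sigma N$. Let $X_{n+1}$ be a cone of the adjoint map $\infty_!N\to X^+$. The diagram $\infty_!N$ has value $N$ at $\infty$ and vanishes elsewhere. So $X^+\to X_{n+1}$ is invertible on $P^-$, and at $\infty$ it is isomorphic to $\varphi$ under $FA$.

Let $\iota:I\to P_{n+1}$ be the inclusion, and let $A'$ be the full subcategory $I\cup\{\infty\}$, in which $\infty$ is terminal. The natural transformation $\iota\Rightarrow p$ makes $I\times[1]$ an object of $\W$, and there are maps
\[A\longrightarrow I\times[1]\longleftarrow(I,\iota)\longrightarrow A'.\]
On $I\times[1]$, the diagram $X_{n+1}$ is the pullback of $p^*X_n$ along the projection, which is cofinal. So $F$ takes the first two maps to the identity of $FA$, under the resulting identifications. It takes the third to a map isomorphic to $\varphi$ under $FA$.
\end{proof}

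\begin{lemma}\label{morphism}
The functor $F$ extends to a pseudonatural transformation $F_I:\W^I\to\D(I)$, which inverts pointwise weak equivalences.
\end{lemma}

\begin{proof}
A diagram $A:I\to\W$ gives functors $\pi:\int A\to I$ and $p:\int A\to P$. Put $F_I(A)=\pi_!p^*X$. A map $A\to A'$ gives a functor $g:\int A\to\int A'$ over $I$ and over $P$, and $F_I$ of this map is induced by the counit $g_!g^*\to1$.

The base change isomorphisms of (F2) are the pseudonaturality constraints. They are coherent because mates are compatible with pasting. For respect for 2-morphisms, consider $\alpha:u_0\Rightarrow u_1:I'\to I$. There are canonical functors $k_\epsilon:\int Au_\epsilon\to\int A$ and $g:\int Au_0\to\int Au_1$, and a transformation $k_0\Rightarrow k_1g$ consisting of cocartesian arrows. This transformation lies over $\alpha$, and $p$ sends it to the identity. Taking mates therefore identifies $\alpha^*F_I(A)$ with $F_{I'}(A\alpha)$, as required. The last assertion holds because $F_I(A)_i\cong F(A(i))$.
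\end{proof}

Call a map of $\W$ a \emph{cofibration} if it is isomorphic to the inclusion of a sieve $U\subset I$ such that, for every $i\in I$, the presheaf $I(-,i)|_U$ is a finite coproduct of representables. This is a variant of Thomason's Dwyer maps \cite{thomason}.

\begin{lemma}\label{pushouts}
The category $\W$ is a category of cofibrant objects, and $F_\square$ takes pushouts along cofibrations to cocartesian squares.
\end{lemma}

\begin{proof}
Isomorphisms, composites of cofibrations, and maps out of $\emptyset$ are cofibrations. Let $U\subset I$ be a cofibration and $g:U\to U'$ any map. The pushout $I'$ is the union of a sieve $U'$ and the full subcategory $I\setminus U$. If $I(-,i)|_U=\coprod_kU(-,u_k)$, then
\begin{equation}\label{collage}
I'(x,i)=\coprod\nolimits_kU'(x,gu_k)\qquad(x\in U',\ i\in I\setminus U).
\end{equation}
So $I'$ is homotopy finite, and $U'\subset I'$ is a cofibration. Write $G:I\to I'$ for the other map to the pushout.

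Let $S$ be the image of this square under $F_\square$. Let $M$ be the Grothendieck construction of the span $U'\leftarrow U\to I$, and $r:M\to I'$ the canonical functor, which lies over $P$. By (F2), the comparison map $\colim_\ulcorner S\to S_{(1,1)}$ is $F(r)$. We claim that $r$ is cofinal.

If $x\in I\setminus U$, then $x\downarrow r=x\downarrow I$ has an initial object. If $x\in U'$, then $x\downarrow r$ is the Grothendieck construction of the span
\[x\downarrow U'\longleftarrow x\downarrow g\longrightarrow x\downarrow G.\]
By \eqref{collage}, the right leg has a right adjoint, which sends $(i,\xi:x\to gu_k)$ to $(u_k,\xi)$. Hence the Grothendieck construction of the left leg is coreflective in $x\downarrow r$. It in turn contains $x\downarrow U'$ as a reflective subcategory, and this has an initial object. The claim follows, and $S$ is cocartesian by (F3). In particular, pushouts of trivial cofibrations are trivial.

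It remains to factor a map $f:A\to B$. Let $\Lambda$ be the poset $0\to1\leftarrow2$. The projection $A\times\Lambda\to A$ is cofinal, so $A\times\{2\}\subset A\times\Lambda$ is a trivial cofibration. Its pushout along $f$ is a trivial cofibration $B\to C$, whose canonical retraction $C\to B$ is then a weak equivalence. The inclusion $A\times\{0\}\subset C$ is a cofibration, and its composite with this retraction is $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{countable}]
Choose $P$ and $X$ as in Lemma \ref{universal}, and let $\C$ be the $\infty$-categorical localization of $\W$. By Theorem \ref{cofcat}(3) and Lemma \ref{morphism}, we obtain a pseudonatural transformation $F:\HO(\C)\to\D$. It preserves the initial object. Every span in $\C$ comes from a span in $\W$ with one leg a cofibration, so $F$ preserves cocartesian squares by Lemma \ref{pushouts}. In particular it preserves finite coproducts.

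We show that $F:\Ho(\C)\to\D([0])$ is an equivalence. It is conservative by Theorem \ref{cofcat}(2). It is essentially surjective by $(*)$ with $A=\emptyset$.

For fullness, let $\varphi:FA\to FB$. Apply $(*)$ to $(\varphi,1):F(A\sqcup B)\to FB$ to get $(f,s):A\sqcup B\to B'$. Then $Fs$ is invertible, so $s$ is invertible, and $\varphi=F(s^{-1}f)$.

For faithfulness, let $f,g:A\to B$ satisfy $Ff=Fg$. Form the pushout $C$ of $A\leftarrow A\sqcup A\to B$ in $\C$, where the maps are the codiagonal and $(f,g)$. The map $k:B\to C$ satisfies $kf=kg$ in $\Ho(\C)$. By (F4), $FC$ is a weak pushout, so $Fk$ has a retraction. Apply $(*)$ to this retraction to get $s:C\to B'$. Then $F(sk)$ is invertible, hence so is $sk$, and $f=g$.

It follows that $[A,\emptyset]$ is a singleton for every $A\in\C$. Applying this also to the finite colimits $S^n\otimes A$ shows that $\Map(A,\emptyset)$ is contractible. So $\C$ is pointed and $F$ is exact. Thus $F$ commutes with suspension, and $\Sigma$ is an equivalence on $\Ho(\C)$. By the last assertion of Theorem \ref{cofcat}, it is an equivalence on $\C$, so $\C$ is stable \cite[1.4.2.27]{ha}. Lemma \ref{levelwise} now shows that $F$ is an equivalence of derivators.
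\end{proof}

\begin{cor}\label{sequence}
A Verdier sequence $\A\to\D\xrightarrow{q}\E$ with $\D([0])$ countable is equivalent to the image under $\HO$ of a sequence $\C'\to\C\to\C/\C'$, where $\C$ is stable and $\C'$ is thick.
\end{cor}

\begin{proof}
We may assume that $\D=\HO(\C)$. Let $\C'$ be spanned by $\ker q_{[0]}$. Then $\A\to\D$ lands in $\HO(\C')$, and is an equivalence onto it by Lemma \ref{levelwise}. By the same lemma, $q$ and $\HO(\C)\to\HO(\C/\C')$ are both given at each $J$ by the Verdier localization at $\Ho((\C')^J)$. The universal property of localization makes them pseudonaturally equivalent under $\D$.
\end{proof}

\subsection*{Proof of localization and additivity}

Regard a triangulated derivator $\D$ as a many-sorted structure. Its sorts are the objects and the arrows of each $\D(J)$. It carries the category structures, the functors $u^*$ and the transformations $\alpha^*$. The language is countable. Each axiom of a triangulated derivator is a family of first-order sentences, since adjoints can be described by universal arrows. Being invertible, zero or cocartesian is also a first-order condition.

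By the L\"owenheim--Skolem theorem, $\D$ is the directed union of its countable elementary substructures $\D_\lambda$. Each is a triangulated derivator, and the inclusions preserve and reflect models of sketches. So $\Phi_\D$ is the filtered colimit of the $\Phi_{\D_\lambda}$, and hence
\begin{equation}\label{union}
H_\D\simeq\colim_\lambda H_{\D_\lambda}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Each $H_{\D_\lambda}$ is homological, by Proposition \ref{countable} and Theorem \ref{agreement}. By \eqref{union}, so is $H_\D$. This proves the first assertion, and (1) is part of Corollary \ref{functor}.

For (2), regard the whole sequence $\A\xrightarrow{i}\D\xrightarrow{q}\E$ as one structure, including the pseudonaturality constraints of $i$ and $q$. Being a Verdier sequence is a first-order property. Indeed, the condition on $i_{[0]}$ clearly is, and the condition on $q_{[0]}$ says three things:
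\begin{itemize}
\item $q_{[0]}$ is essentially surjective;
\item every map $qY\to qY'$ has the form $q(s)^{-1}q(f)$;
\item if $q(f)=0$, then $sf=0$ for some $s$ with $q(s)$ invertible.
\end{itemize}
So the sequence is a directed union of countable Verdier sequences $\A_\lambda\to\D_\lambda\to\E_\lambda$, and \eqref{union} holds for each of its terms.

The zero derivator is a zero object of $\Der$, and zero morphisms have no nontrivial automorphisms. So all these sequences are null sequences in a unique way, compatibly with the inclusions. Also $H_0\simeq h_{E(0)}$ is contractible. We thus obtain a null sequence $H_\A\to H_\D\to H_\E$, which is the filtered colimit of the null sequences $H_{\A_\lambda}\to H_{\D_\lambda}\to H_{\E_\lambda}$. By Corollary \ref{sequence} and Theorem \ref{agreement}, each of the latter is the image under $h$ of a fiber sequence $E(\C')\to E(\C)\to E(\C/\C')$. They are therefore exact, and so is their colimit. Corollary \ref{lifting} now gives (2).

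For (3), note that $\mathrm{Ex}(\D)$ is the directed union of the $\mathrm{Ex}(\D_\lambda)$, with inclusions that preserve and reflect models. So $H_{\mathrm{Ex}(\D)}\to H_\D\times H_\D$ is the filtered colimit of the same maps for the $\D_\lambda$. If $\D_\lambda\simeq\HO(\C)$, then $\mathrm{Ex}(\D_\lambda)\simeq\HO(S_2\C)$, where $S_2\C$ is the $\infty$-category of cofiber sequences in $\C$. The map $E(S_2\C)\to E(\C)\oplus E(\C)$ is an equivalence, because $E$ is localizing and the sequence $\C\to S_2\C\to\C$ is split. Theorem \ref{agreement} completes the proof.
\end{proof}

\subsection*{The limits of the result}

The functor $\widehat K$ takes values in the homotopy category of spectra. By the theorem of To\"en and Vezzosi \cite{tv}, it cannot be lifted, compatibly with agreement, to a coherent functor from $\Der_K$ to $\Sp$. This is also why it escapes the universal property in \cite{mr2}, which concerns point-set functors. The coherent object is $H$, and it is Theorem \ref{adams} that lets us pass from $H$ to spectra with no loss at the level of homotopy categories. We have not determined whether unstable right derivators without a model lie in $\Der_K$.

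\end{document}
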